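\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H_1}
\newcommand{\dist}{\operatorname{dist}}

\title[Averages over curves and the Heisenberg group]{Estimates for curved X-ray transforms and maximal functions on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study integrals over a real analytic family of curves in $\R^n$, $n\ge3$, with locally one curve through each point in each direction. For $2<p<\infty$ they gain more than $1/p$ derivatives in $L^p$ exactly when no hypersurface is totally geodesic for the family. We apply this to maximal functions along curves in the first Heisenberg group. It turns out that the maximal theorem for convex hypersurfaces on two step groups extends to horizontal dimension two for analytic curves, and that it fails there for some smooth curves, for every finite $p$.
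\end{abstract}

\maketitle

\section{Introduction}
Let $d\ge2$, let $\Omega$ be open in $\R^{2d}\times\R$, and let $\gamma:\Omega\to\R^d$ be real analytic with
\begin{equation}\label{nd}
\det \partial_z\big(\gamma(z,s),\partial_s\gamma(z,s)\big)\ne0.
\end{equation}
Each $z$ determines a curve $s\mapsto(s,\gamma(z,s))$ in $\R^{d+1}$, and \eqref{nd} says that locally a point and a direction determine one curve. The geodesics of an analytic Riemannian metric are an example. For $\chi\in C_0^\infty(\Omega)$ put
$$T_\chi f(z)=\int f(s,\gamma(z,s))\chi(z,s)\,ds.$$
Let $L^p_\sigma$ be the Sobolev space of order $\sigma$. It is classical that $T_\chi$ gains half a derivative in $L^2$. Interpolation with $L^\infty$ shows that it maps $L^p$ to $L^p_\sigma$ for $\sigma<1/p$, $2<p<\infty$. For straight lines the order $1/p$ cannot be exceeded. We shall determine the families for which it can.

A piece of analytic hypersurface $H\subset\R^{d+1}$ is called \emph{totally geodesic} if there are a submanifold $Z_0\subset\R^{2d}$ of dimension $2d-2$ and an open interval $I$ such that $Z_0\times I\subset\Omega$ and $(s,\gamma(z,s))\in H$ on $Z_0\times I$. By \eqref{nd}, this means that the curves issuing from some nonempty open set of tangent directions of $H$ remain in $H$ for a while.

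\begin{theorem}\label{t1}
Let $2<p<\infty$. The following conditions are equivalent.
\begin{enumerate}
\item The family $\gamma$ has no totally geodesic hypersurface.
\item For every $\chi\in C_0^\infty(\Omega)$ there is $\epsilon>0$ such that $T_\chi$ is bounded from $L^p(\R^{d+1})$ to $L^p_{1/p+\epsilon}(\R^{2d})$.
\end{enumerate}
\end{theorem}

For instance, (2) holds for the geodesics of a complex hyperbolic space of complex dimension at least two, and fails for those of a real hyperbolic space. Smoothing beyond $1/p$ is known for variable plane curves with cinematic curvature \cite{So,MSS} and for Euclidean translates and dilates of a nondegenerate space curve \cite{BGHS2,KLO}. For three-parameter families of curves in $\R^3$ with fold singularities, the order $1/p$ is obtained in \cite{PS}. See \cite{So2} for the influence of curvature on Nikodym maximal functions along geodesics.

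The order $1/p$ is the price of a supremum over one parameter, so Theorem \ref{t1} leads to maximal theorems. Let $\HH$ be $\R^3$ with the product and dilations
$$(x,y,u)(x',y',u')=(x+x',y+y',u+u'+(xy'-yx')/2),$$
$A_t(x,y,u)=(tx,ty,t^2u)$. The form $\vartheta=du-(x\,dy-y\,dx)/2$ is left invariant. Let $\Gamma=(\omega_1,\omega_2,\omega_3)$ be a curve in $\HH$, defined near $[0,1]$, and put $\omega=(\omega_1,\omega_2)$. We assume that
\begin{equation}\label{curv}
\det(\omega',\omega'')\ne0,\qquad \vartheta(\Gamma')\ne0 .
\end{equation}
For continuous $f$ define
$$M_\Gamma f(g)=\sup_{t>0}\int_0^1|f(g\,A_t\Gamma(r))|\,dr .$$
By a \emph{saddle} we mean a surface
\begin{equation}\label{saddle}
u=\tfrac12\ell_1\ell_2+b\ell_1+c,
\end{equation}
where $b,c\in\R$ and $\ell_1,\ell_2$ are linear forms in $(x,y)$ with $d\ell_1\wedge d\ell_2=dx\wedge dy$.

\begin{theorem}\label{t2}
Suppose that $\Gamma$ is analytic, satisfies \eqref{curv} and lies in no saddle. Then $M_\Gamma$ is bounded on $L^p(\HH)$ if and only if $p>2$.
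\end{theorem}

On a saddle $\vartheta=(\ell_2+b)\,d\ell_1$. Hence no closed curve satisfying \eqref{curv} lies in one.

\begin{theorem}\label{t3}
Suppose that $\Gamma$ is smooth, satisfies \eqref{curv} and has a subarc in a saddle with $(b,c)\ne(0,0)$. Then $M_\Gamma$ is unbounded on $L^p(\HH)$ for every $p<\infty$.
\end{theorem}

We do not decide the case $b=c=0$. It does not occur for curves in the plane $u=0$, and for these we get the following answer. We write $M_\omega=M_{(\omega,0)}$.

\begin{theorem}\label{t4}
\begin{enumerate}
\item Let $\omega$ be an analytic plane curve with nonvanishing curvature and with no tangent line through the origin. If $\omega$ lies in a hyperbola with an asymptote through the origin, then $M_\omega$ is unbounded on $L^p(\HH)$ for all $p<\infty$. Otherwise it is bounded exactly for $p>2$.
\item There is a closed convex $C^\infty$ curve $\omega$ with nonvanishing curvature, surrounding the origin, such that $M_\omega$ is unbounded on $L^p(\HH)$ for all $p<\infty$.
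\end{enumerate}
\end{theorem}

Maximal functions of this kind were introduced by Nevo and Thangavelu \cite{NT} for horizontal spheres. The sharp range on the higher Heisenberg groups is due to \cite{MS,NaT}. Ryu and Seeger \cite{RS} treated every two step group of horizontal dimension $k\ge3$ and every smooth convex hypersurface of nonvanishing curvature around the origin, and proved boundedness for $p>k/(k-1)$. Theorem \ref{t4} deals with the remaining case $k=2$, in which a nonabelian group is $\HH$ times a Euclidean factor. That case is recorded as open in \cite{RS,R}. For the circle, estimates on radial functions are in \cite{BGHS,LL}, and an approach through a cone in $\R^4$ was proposed in \cite{Ki}. Lacunary suprema are treated in \cite{GHW}. The circle is one of the curves covered by Theorem \ref{t4}, but the point of the theorem is the dependence on the curve, which occurs neither in the plane \cite{B} nor for $k\ge3$.

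Our plan comes from Sato's paper \cite{S}. There, following Tao \cite{T} (see also Christ \cite{C}), Fourier decay is replaced by an iteration. One composes until the resulting map has a nontrivial Jacobian, discards the set where the Jacobian is small, and uses it on the rest. Littlewood--Paley theory on the group then sums the scales. We carry out the iteration in phase space, in the combinatorial form of \cite{C2,TW}. To reach a situation where it applies, we use the multilinear restriction theorem \cite{BCT}, the broad and narrow alternative of \cite{BG}, and a rescaling of strips like that in \cite{L,V}.

Section 2 contains preliminaries. The iteration is in Section 3 and the Fourier analysis in Section 4. Theorem \ref{t1} is proved in Section 5, Theorem \ref{t2} in Section 6, and Theorems \ref{t3} and \ref{t4} in Section 7. We write $X\lesssim Y$ for $X\le CY$. The spectrum of a function is the support of its Fourier transform.

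\section{Preliminary results}
Fix $(z_0,s_0)\in\Omega$. We work in a small compact neighborhood $Z\times I_0$, where $|I_0|\le1$ is a power of $2$. A prime denotes $\partial_s$. By \eqref{nd}, the curves solve an analytic equation $y''=W(s,y,v)$, $v=y'$. The $2d\times d$ matrix $M=(\partial_z\gamma)^t$ satisfies $M''=MW_y^t+M'W_v^t$. Define $Q$ and $E$ by
\begin{equation}\label{Q}
Q'=-\tfrac12W_v^tQ,\quad Q(z,s_0)=\mathrm{Id},\qquad E=MQ .
\end{equation}
Then the square matrix $[E,E']$ is invertible, and
\begin{equation}\label{jac}
E''=ER
\end{equation}
with an analytic $d\times d$ matrix $R(z,s)$. This is the usual normal frame (see \cite{AD}). We may assume that $Q$ is close to the identity.

For $\beta\in\R^d$ write $\beta=(\beta_1,\bar\beta)$. For $b\in\R^{d-1}$ put
$$e(z,s,b)=\overline{R\beta}-(R\beta)_1b,\qquad \beta=(1,b).$$
For bounded $b$ we have $|e|\sim|\beta\wedge R\beta|$.

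Let $\mathcal F$ consist of the functions on $I_0$ obtained by fixing $z\in Z$ and forming any real polynomial of degree at most $6$ in the entries of $R$ and $[E,E']^{-1}$.

\begin{lemma}\label{remez}
If $Z\times I_0$ is small enough, there are $C,c_1>0$ such that every nonzero $g\in\mathcal F$ satisfies
$$\|g\|_{C^2}\le C\|g\|_\infty,\qquad |\{s\in I_0:|g(s)|\le t\|g\|_\infty\}|\le Ct^{c_1}\quad(t>0).$$
\end{lemma}
\begin{proof}
Let $\mathbf g(z,s)$ be the vector of all the monomials involved. The ring of analytic germs at $(z_0,s_0)$ is Noetherian. Hence $\partial_s^N\mathbf g=\sum_{k<N}a_k\partial_s^k\mathbf g$ near that point, for some $N\ge3$ and analytic scalar functions $a_k$. Every $g\in\mathcal F$ solves this equation, so
$$\sum_{k<N}|g^{(k)}(s)|\sim\|g\|_{C^{N-1}}\sim\|g\|_{C^N}\qquad(s\in I_0).$$
By the interpolation inequality for derivatives, these quantities are comparable to $\|g\|_\infty$. So $I_0$ splits into boundedly many intervals, on each of which $|g^{(k)}|\gtrsim\|g\|_\infty$ for one $k<N$. Van der Corput's sublevel set estimate finishes the proof.
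\end{proof}

Put $m=2d$. Fix $w(x)\sim(1+|x|)^{-2m}$ on $\R^m$ with compact spectrum. For a cube $D$ with center $x_D$ and side $r$, let $w_D(x)=w((x-x_D)/r)$. We have
\begin{equation}\label{orth}
\int\Big|\sum g_j\Big|^2w_D\lesssim\sum\int|g_j|^2w_D
\end{equation}
if the spectrum of each $g_j$ is within $O(1/r)$ of boundedly many of the other spectra.

We recall the theorem of Bennett, Carbery and Tao \cite[Theorem 1.16, Lemma 2.2]{BCT}. Take $m$ pieces of hypersurface in $\R^m$ with parametrizations bounded in $C^2$, such that the determinant of their unit normals is bounded below for every choice of points. If $r\ge1$ and $g_j$ has spectrum within $O(1/r)$ of the $j$th piece, then for each ball $B$ of radius $r$ and each $\epsilon>0$
\begin{equation}\label{bct}
\int_B\prod_{j=1}^m|g_j|^{2/(m-1)}\le C_\epsilon r^\epsilon\prod_{j=1}^m\big(r^{-1}\|g_j\|_2^2\big)^{1/(m-1)} .
\end{equation}

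\begin{lemma}\label{spread}
Let $0<\nu<1/2$, $r\ge1$ and $k\le m$. For $1\le i\le k$ let $S_i\subset\R^m$ be the image of a box with sides in $[\nu,1/\nu]$ under a map $\Psi_i$ such that $\|\Psi_i\|_{C^2}\le1/\nu$ and $|\Psi_i(t)-\Psi_i(t')|\ge\nu|t-t'|$. Suppose that
\begin{equation}\label{trans}
\max_i\dist(v,T_{\xi_i}S_i)\ge\nu\quad\text{whenever $\xi_i\in S_i$ and $|v|=1$.}
\end{equation}
Let $g_i\in L^2$, $|g_i|\le1$, have spectrum within $(\nu r)^{-1}$ of $S_i$. Let $D$ be a cube of side $r$ with $\mathcal E:=\sum_i\int|g_i|^2w_D\le r^{m-1}/\nu$. Then
$$\Big|\Big\{x\in D:\ \min_i\sup_{|y|\le1/\nu}|g_i(x+y)|\ge\nu\Big\}\Big|\le C\nu^{-C}r^{-1/(2m)}\mathcal E,$$
where $C$ depends only on $m$.
\end{lemma}
\begin{proof}
Split each $g_i$ smoothly into $O(\nu^{-C})$ pieces whose spectra have diameter a large fixed power of $\nu$. The pieces have gradients $O(\nu^{-C})$. So, if $x$ is in the set to be measured, each $g_i$ has a piece $g$ with
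\begin{equation}\label{low}
\int_{|y|\le2/\nu}|g(x+y)|^{2/(m-1)}dy\gtrsim\nu^C .
\end{equation}
At a cost $\nu^{-C}$ we fix one piece for each $i$. If $r$ is less than a fixed power of $1/\nu$, the inequalities of H\"older and Chebyshev suffice.

Otherwise choose $\xi_i\in S_i$ next to the spectrum of the $i$th piece. By \eqref{trans} we can select successively $m$ unit vectors, each normal to some $S_i$ at $\xi_i$, whose determinant is at least $\nu^m$ in modulus. An index $i$ may be used several times. By adding straight directions, enlarge the corresponding part of $S_i$ to a hypersurface with the selected normal. Translate these hypersurfaces to the origin, make their normals orthonormal by a linear map, and dilate. They then satisfy the hypotheses of \eqref{bct} with absolute constants, and all distortions are $O(\nu^{-C})$.

Apply \eqref{bct} to translates of the $m$ corresponding pieces, each multiplied by a Schwartz function adapted to $D$ with spectrum in a ball of radius $1/r$. Integrating over the translations and using \eqref{low}, we bound the measure by
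$$C\nu^{-C}r^\epsilon(\mathcal E/r)^{m/(m-1)}\le C\nu^{-C}r^{\epsilon}(\nu r)^{-1/(m-1)}\mathcal E .$$
Take $\epsilon=1/(2m)$.
\end{proof}

\section{Iterated flows}
In this section we assume that there is no totally geodesic hypersurface. Let $\mathcal M=Z\times I_0\times[-1/2,1/2]^{d-1}$. For $\zeta=(z,s,b)$ near $\mathcal M$ put $y=\gamma(z,s)$, $v=\gamma'(z,s)$, $\eta=Q(z,s)(1,b)$, and
$$x=(s,\bar y),\quad P=(\eta\cdot v,-\bar\eta)/\eta_1,\quad V=(1,\bar v),\quad \pi(\zeta)=(x,y_1,P)\in\R^{2d+1}.$$
Thus $\pi(\zeta)$ records a point of the curve and a hyperplane containing its tangent. We have $v_1=P\cdot V$, and $(\pi,\bar v)$ is a second system of local coordinates. The contact form on $\R^{2d+1}$ is
$$\theta=dy_1-P\cdot dx=\eta\cdot(dy-v\,ds)/\eta_1 .$$

Let $U=\partial_s$ in the coordinates $(z,s,b)$. For fixed $\pi$, let $q$ be the function homogeneous of degree $2$ such that $q(1,\bar v)=\eta\cdot W/(2\eta_1)$. By \eqref{Q}, $UP_k=\partial_kq(V)$ for $k\ge2$. Differentiating $v_1=P\cdot V$ gives $(UP)\cdot V=2q(V)$. By Euler's identity,
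\begin{equation}\label{lift}
d\pi(U)=(V,\ P\cdot V,\ \nabla q(V)).
\end{equation}

Let $U^t$ be the flow of $U$, and let $Y^u$, $u\in\R^{d-1}$, add $u$ to $\bar v$ while fixing $\pi$. For small $\mathbf t=(t_1,u_1,\dots,t_k,u_k)\in\R^{kd}$ define
$$\Phi^k_\zeta(\mathbf t)=Y^{u_k}U^{t_k}\cdots Y^{u_1}U^{t_1}\zeta .$$

\begin{lemma}\label{geom}
For each $\zeta\in\mathcal M$ there is $k$ such that either $e\circ\Phi^k_\zeta$, or some minor of order $d+3$ of the differential of $\pi\circ\Phi_\zeta^k$, does not vanish identically near $0$.
\end{lemma}
\begin{proof}
Suppose not. The generic rank of $\Phi^k_\zeta$ is bounded and nondecreasing in $k$, so it is the same for some $k$ and $k+1$. Near a point of maximal rank close to $0$, the image of $\Phi_\zeta^k$ is then a manifold $\mathcal O$ tangent to $U$ and to $\partial_{v_2},\dots,\partial_{v_d}$. Locally $\mathcal O=\pi^{-1}(O)$ for a manifold $O$. By our supposition, $\dim O\le d+2$ and $e=0$ on $\mathcal O$.

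We first show that $q$ is a quadratic form at each point of $O$. The vectors \eqref{lift}, with $V$ in an open cone, span a subspace $\mathcal D\subset TO\cap\ker\theta$. Fix $V_0$ in the cone, and let $B=\nabla^2q(V_0)$ and $q_0(V)=q(V)-BV\cdot V/2$. Differentiating \eqref{lift}, we see that $\mathcal D$ contains $(X,P\cdot X,BX)$ for all $X\in\R^d$. So it also contains all $(0,0,\nabla q_0(V))$.

If these gradients span at most a line, then $q_0$ is a function of one linear form. By homogeneity it is quadratic, and it vanishes since $\nabla^2q_0(V_0)=0$. Hence $\dim\mathcal D\ge d+2$, and so $TO=\mathcal D$, on the open subset of $O$ where $q$ is not quadratic. An integral manifold of $\theta$ has dimension at most $d$, so this subset is empty.

Write $q(V)=\frac12\sum q_{ij}V_iV_j$ with $q_{ij}=q_{ji}$. The fields
$$X_i=\partial_{x_i}+P_i\partial_{y_1}+\sum_jq_{ij}\partial_{P_j}$$
are tangent to $O$, and
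$$[X_i,X_l]=\sum_jC_{ilj}\partial_{P_j},\qquad C_{ilj}=X_iq_{lj}-X_lq_{ij}.$$
We claim that $C=0$.

On $\mathcal O$, transport $\partial_{v_l}$, $l\ge2$, by $U^t$. In the coordinates $(z,s,b)$ the transported vector is constant. Let $\dot z$ be its $z$ component and $J=\partial_z\gamma\,\dot z$. The value of $\eta_1\theta$ on it is $\eta\cdot J=E(1,b)\cdot\dot z$. Initially $J=0$ and $\eta\cdot J'=0$. Since $e=0$, \eqref{jac} shows that $(\eta\cdot J)''$ is a smooth multiple of $\eta\cdot J$. Therefore $\eta\cdot J\equiv0$. It follows that $\theta(\mathrm{ad}_U^{\,j}\partial_{v_l})=0$ for all $j$, and so
$$d\theta(U,\mathrm{ad}_U^{\,2}\partial_{v_l})=0 .$$
Now $d\theta(U,\cdot)=\sum_jV_j(dP_j-\sum_iq_{ij}dx_i)$, which annihilates all $X_i$ and $\partial_{v_i}$. Modulo these fields, $\mathrm{ad}_U^{\,2}\partial_{v_l}=-\sum_iV_i[X_i,X_l]$. Thus
$$\sum_{i,j}C_{ilj}V_iV_j=0$$
for $l\ge2$. The same holds for $l=1$, because $\sum C_{ilj}V_iV_lV_j=0$. So $C$ is skew in all three indices. Its cyclic sum vanishes by definition, and the claim follows.

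By the Frobenius theorem the fields $X_i$ have an integral manifold. It is the graph of $(\varphi,\nabla\varphi)$ for an analytic function $\varphi(x)$, and $U$ is tangent to its preimage in $\mathcal O$. Then $y_1=\varphi(x)$ is totally geodesic, a contradiction.
\end{proof}

Let $h>0$ be small and $\mathcal M_h=\mathcal M\cap h\mathbb Z^{3d}$. A \emph{row} is the set of points of $\mathcal M_h$ with given $(z,b)$. A \emph{column} is the set of points of $\mathcal M_h$ mapped by $\pi$ into a given cube of the grid of mesh $h$. A row has $O(h^{-1})$ points and a column has $O(h^{1-d})$ points.

\begin{lemma}\label{split}
There is $c_0\in(0,1/20)$ with the following property. Suppose that $S\subset\mathcal M_h$ meets at most $h^{-d-9/4}$ columns and that $|e|\le h^{1/2}$ on $S$. Then $S$ is a disjoint union $S_1\cup S_2$, where $S_1$ has $O(h^{-1+c_0})$ points in each row and $S_2$ has $O(h^{1-d+c_0})$ points in each column.
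\end{lemma}
\begin{proof}
By compactness we may assume that $S$ lies in a small neighborhood of one point $\zeta_0$. Let $\mathcal J(\zeta,\mathbf t)$ be a component of $e\circ\Phi^k_\zeta$, or a minor, supplied by Lemma \ref{geom} at $\zeta_0$. Some iterated directional derivative of $\mathcal J$ in $\mathbf t$ is nonzero at $(\zeta_0,0)$. Hence, for $\mathbf t$ in a small ball and uniformly for $\zeta$ near $\zeta_0$,
\begin{equation}\label{sub}
|\{\mathbf t:|\mathcal J(\zeta,\mathbf t)|\le\sigma\}|\lesssim\sigma^c .
\end{equation}
We claim that there is $c'>0$ such that, for every fixed $C$,
\begin{equation}\label{few}
|\{\mathbf t:\dist(\Phi^k_\zeta(\mathbf t),S)\le Ch\}|\lesssim h^{c'}.
\end{equation}
If $\mathcal J$ comes from $e$, this follows at once from \eqref{sub}.

If $\mathcal J$ is a minor, use \eqref{sub} with $\sigma=h^{1/(4d+16)}$ and freeze the variables which do not enter the minor. We obtain a map between subsets of $\R^{d+3}$ with Jacobian $\mathcal J$. It sends the set in \eqref{few} into a set of measure $O(h^{d+3}h^{-d-9/4})$. The region $|\mathcal J|>\sigma$ is covered by $O(\sigma^{-d-3})$ cubes, of side a small multiple of $\sigma$, on which the map is injective. So this region contributes $O(\sigma^{-d-4}h^{3/4})=O(h^{1/2})$. This proves \eqref{few}.

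Now remove points from $S$ as follows. If a row contains at least one and at most $h^{-1+c_0}$ remaining points, move them to $S_1$. If a column contains at least one and at most $h^{1-d+c_0}$ remaining points, move them to $S_2$. Repeat as long as possible. Each row or column is used at most once, so it suffices to show that nothing remains.

If a point $\zeta$ remains, there are at least $h^{-kd+2kc_0}$ chains of $2k$ steps from $\zeta$ through remaining points, alternately along rows and columns. The increments of $s$ and $\bar v$ along a chain give a vector $\mathbf t$ for which the successive flows follow the chain up to $O(h)$. Hence the balls of radius $h$ about these vectors have bounded overlap and lie in the set in \eqref{few}. This gives $h^{2kc_0}\lesssim h^{c'}$, which is false for small $h$ if $c_0<c'/(2k)$.
\end{proof}

\section{Estimates near a ruled cone}
A \emph{model} is a function $\tilde E=\Lambda E(z,\cdot)L$, where $z\in Z$ and $\Lambda,L$ are constant invertible matrices with $[\tilde E,\tilde E'](s_0)=\mathrm{Id}$. It satisfies $\tilde E''=\tilde E\tilde R$ with $\tilde R=L^{-1}RL$. We define $\tilde e(s,b)$ from $\tilde R$ as in Section 2. The model has \emph{size} $A$ if $\sup|\tilde R|\le A$. By Lemma \ref{remez}, $\|\tilde R\|_{C^2}$, $\|\tilde E\|_{C^4}$ and $[\tilde E,\tilde E']^{-1}$ are then bounded in terms of $A$.

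In the next lemma we drop the tildes. Constants may depend on $A$, but exponents may not. Put
$$\Sigma(I,J)=\{\mu E(s)(1,b): s\in I,\ b\in J,\ 1/4\le\mu\le4\}.$$

\begin{lemma}\label{step}
There are positive integers $N_1<N_2$, independent of $A$, with the following property. Let $E$ be a model of size $A$, and let $K$ be a power of $2$, large in terms of $A$. Put $\rho=K^{-N_1}$ and $r=K^{N_2}$. Divide $I_0$ into intervals $I$ of length $1/r$, and $J_0=[0,1]^{d-1}$ into cubes $J$ of side $\rho$. Let $G_{I,J}\in L^2(\R^m)$ have spectrum within $1/r$ of $\Sigma(I,J)$. Extend this notation additively to unions, and suppose that
\begin{equation}\label{sup}
|G_{I,J}|\le|I|\quad\text{whenever $J$ is a rectangular box.}
\end{equation}
Let $\tau$ run over the dyadic cubes of side $\rho$ in $I_0\times J_0$. Then, outside a set of measure $O(K^{-1}\sum_\tau\|G_\tau\|_2^2)$,
\begin{equation}\label{stepc}
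|G_{I_0,J_0}|\le C\max_J|G_{I_0,J}|+C/K,
\end{equation}
where $J$ runs over the dyadic cubes of side $1/K$ such that $|e|\le C/K$ on $I_0\times J$. An empty maximum is zero.
\end{lemma}
\begin{proof}
Write $G=G_{I_0,J_0}$. For $|\beta|,|\beta^*|\sim1$ and small $|s-s^*|$,
$$|E(s)\beta-E(s^*)\beta^*|\gtrsim|s-s^*|+|\beta-\beta^*| .$$
This justifies the uses of \eqref{orth} below, and gives the lower Lipschitz bounds required in Lemma \ref{spread}. Let $(s_\tau,b_\tau)$ be the center of $\tau$. The corresponding tangent space of $\Sigma$ is
$$T_\tau=E(s_\tau)\R^d+\R E'(s_\tau)(1,b_\tau).$$

Tile $\R^m$ by cubes $D$ of side $1/\rho$. Call $\tau$ \emph{significant} for $D$ if $\sup_D|G_\tau|>\rho^{d+1}$. The other $\tau$ contribute at most $\rho$ on $D$ in total. Call $D$ \emph{narrow} if some unit vector $v$ satisfies $\dist(v,T_\tau)\le C_0\rho$ for all significant $\tau$, and \emph{broad} otherwise. Here $C_0$ is a large constant.

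\emph{Broad cubes.} Among the unit normals to the significant $T_\tau$, choose $n_1,\dots,n_m$ with the largest determinant in modulus. Let $\tau_1,\dots,\tau_m$ be the corresponding cubes. By Cramer's rule, every other such normal is a combination of the $n_i$ with coefficients in $[-1,1]$. So $\max_i|v\cdot n_i|>C_0\rho/m$ for every unit $v$. Tangent spaces vary by $O(\rho)$ on $\Sigma(\tau_i)$, and hence \eqref{trans} holds for these surfaces with $\nu=\rho^{d+1}$.

For a cube $D^*$ of side $r$, \eqref{orth} and \eqref{sup}, applied to the intervals of length $1/r$, give $\int|G_\tau|^2w_{D^*}\lesssim r^{m-1}$. Apply Lemma \ref{spread}, and sum over the $m$-tuples and over a tiling by cubes $D^*$. The union of the broad cubes has measure
\begin{equation}\label{broad}
\lesssim\rho^{-C}r^{-1/(2m)}\sum_\tau\|G_\tau\|_2^2 .
\end{equation}

\emph{Narrow cubes.} Fix a narrow $D$ and its vector $v$. Write $v=E(s)\alpha(s)+E'(s)\beta(s)$. Differentiation gives $\alpha=-\beta'$ and $\beta''=R\beta$. In particular $|\beta|+|\beta'|\sim1$, so the set where $|\beta|<1/K$ is covered by $O(1)$ intervals of length $O(1/K)$. Significant $\tau$ satisfy
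\begin{equation}\label{sig}
|\beta(s_\tau)\wedge(1,b_\tau)|\lesssim\rho .
\end{equation}
The function $\Delta=|\beta\wedge\beta'|^2+|\beta\wedge R\beta|^2$ belongs to $\mathcal F$. We distinguish two cases.

\emph{Case $1$: $\|\Delta\|_\infty\le K^{-12}$.} The component of $R\beta$ orthogonal to $\beta$ is at most $\min(C|\beta|,\Delta^{1/2}/|\beta|)\lesssim K^{-3}$. Thus $\beta''=c(s)\beta+O(K^{-3})$ with a bounded scalar $c(s)$. Let $u$ be the direction of the longer of $\beta(s_0)$ and $\beta'(s_0)$. Gronwall's inequality gives $|\beta\wedge u|\lesssim K^{-3}$ on $I_0$. Hence $|u\wedge Ru|\lesssim K^{-2}$ where $|\beta|\ge1/K$. Since $R$ is Lipschitz, $|u\wedge Ru|\lesssim1/K$ everywhere.

By \eqref{sig}, the significant $\tau$ with $|\beta(s_\tau)|\ge1/K$ have $|u\wedge(1,b_\tau)|\lesssim1/K$. These $b_\tau$ therefore lie in $O(1)$ of the cubes $J$ allowed in \eqref{stepc}. Subtract the corresponding $G_{I_0,J}$ from $G$. The remainder consists of terms which are not significant, and of terms over a set of $s$ of measure $O(1/K)$. By \eqref{sup} it is $O(1/K)$ on $D$. So \eqref{stepc} holds on all of $D$.

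\emph{Case $2$: $\|\Delta\|_\infty>K^{-12}$.} Fix an integer $N_0\ge12+1/c_1$. Divide $I_0$ into intervals $I^*$ of length $K^{-N_0-7}$. Call $I^*$ \emph{good} if $|\beta|\ge1/K$ and $\Delta\ge K^{-N_0}$ at one of its points. These bounds then hold on $I^*$ up to a factor $2$. By Lemma \ref{remez}, the other intervals have total length $O(1/K)$.

For $|I|=\rho$ let $J(I)$ be the smallest box, possibly empty, such that $I\times J(I)$ contains all significant $\tau$ over $I$. For a longer dyadic interval $I'$ put $G^{I'}=\sum_{I\subset I'}G_{I,J(I)}$. Then $|G^{I'}|\le|I'|$, and on $D$
$$G=\sum_{I^*\text{ good}}G^{I^*}+O(1/K).$$
Suppose that $x\in D$ and $|G(x)|>C/K$. Then $|G^{I^*}(x)|\ge|I^*|/K$ for some good $I^*$. Cut $I^*$ into $K^2$ equal parts $I'$. At least $K/2$ of them satisfy $|G^{I'}(x)|\ge|I'|/(2K)$. Choose three such parts $I_1,I_2,I_3$, no two adjacent.

Put $\xi=E\beta$. By \eqref{sig}, $|\beta_1|\gtrsim1/K$ on $I^*$, and $G^{I_i}$ has spectrum within $O(K\rho)$ of the two-dimensional cone
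$$S_i=\{\mu\,\xi(s)/\beta_1(s):s\in I_i,\ 1/4\le\mu\le4\}.$$
Its tangent planes are spanned by $\xi$ and $\xi'$. We check \eqref{trans} for these cones.

In the basis $[E,E']$ we have $\xi=(\beta,0)$, $\xi'=(\beta',\beta)$ and $\xi''=2(R\beta,\beta')$. Let $\delta$ be the distance from $\xi''$ to the span of $\xi,\xi'$. Then $\beta'=c\beta+O(\delta)$ and $R\beta=c^*\beta+c\beta'+O(\delta)$ for scalars $c,c^*$ with $|c|\lesssim K$. This gives $\Delta^{1/2}\lesssim K\delta$. Since $|\xi\wedge\xi'|\gtrsim K^{-2}$, we obtain
$$|\xi\wedge\xi'\wedge\xi''|^2\gtrsim K^{-N_0-6}\quad\text{on }I^*.$$
Let $\Pi$ be the orthogonal projection onto the span of $\xi,\xi',\xi''$ at the center of $I^*$. In that three-dimensional space put $n=\Pi\xi\times\Pi\xi'$. This vector is normal to $\xi$ and $\xi'$, and
$$\det(n,n',n'')=\det(\Pi\xi,\Pi\xi',\Pi\xi'')^2 .$$
By divided differences, for $s_i\in I_i$,
$$|\det(n(s_1),n(s_2),n(s_3))|\ge(cK^{-N_0-6}-C|I^*|)\prod_{i<j}|s_i-s_j|\ge K^{-C}.$$
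A unit vector close to a tangent plane of $S_1$ has projection under $\Pi$ of length at least $1/2$. Its product with some $n(s_i)$ is therefore at least $K^{-C}$ in modulus. So \eqref{trans} holds with $\nu=K^{-C}$, where $C$ depends only on $N_0$.

By \eqref{orth} and \eqref{sup}, $\int|G^{I_i}|^2w_D$ is $O(\rho^{1-m})$, and it is also $O(\sum_\tau\int|G_\tau|^2w_D)$. Apply Lemma \ref{spread} on $D$ and sum over the triples. We get
\begin{equation}\label{narrow}
|\{x\in D:|G(x)|>C/K\}|\lesssim K^C\rho^{1/(2m)}\sum_\tau\int|G_\tau|^2w_D,
\end{equation}
with an exponent $C$ independent of $N_1$.

Finally, sum \eqref{narrow} over $D$. Choose $N_1$ and then $N_2$ so large that the factors in \eqref{narrow} and \eqref{broad} are at most $1/K$.
\end{proof}

We return to the original $E$ and iterate this lemma. From now on $h$ is a small power of $2$.

\begin{lemma}\label{iter}
There is $N$ such that the following holds for all small $a>0$ and $0<\kappa\le a$. Fix $z$, and let $\zeta=(z,s,b)$ run over $\mathcal M_h$. Let $G_\zeta\in L^2$ have spectrum within $h^{1-\kappa}$ of $\{\mu E(z,s)(1,b):1/4\le\mu\le4\}$. Suppose that $|\sum_{b\in J}G_{(z,s,b)}|\le h$ for all $s$ and all boxes $J$. Then, outside a set of measure $O(h^{a-d\kappa}\sum_\zeta\|G_\zeta\|_2^2)$,
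$$\Big|\sum_\zeta G_\zeta\Big|\lesssim h^{-Na}\max_b\Big|\sum_sG_{(z,s,b)}\Big|+h^a,$$
where the maximum is over those $b$ with $\sup_s|e(z,s,b)|\le h^{1/2}$. The constants do not depend on $z$ or $h$.
\end{lemma}
\begin{proof}
Let $K\sim h^{-a}$ be a power of $2$. Consider a cube $J=b_0+\ell[0,1]^{d-1}$ such that $|e|\lesssim\ell$ on $I_0\times J$. Define $L$ by $L(1,b)=(1,b_0+\ell b)$, and let $\Lambda=[E(z,s_0)L,E'(z,s_0)L]^{-1}$. Then $\|\Lambda\|\lesssim1/\ell$, and the resulting model has
$$\tilde e(s,b)=e(z,s,b_0+\ell b)/\ell .$$
The first column of $\tilde R$ is bounded because $\tilde e(s,0)$ is. The other columns are bounded because $\|L^{-1}\|\lesssim1/\ell$. So the model has bounded size.

Compose the $G_\zeta$ having $b\in J$ with $\Lambda^t$. This thickens their spectra to $O(h^{1-\kappa}/\ell)$, and multiplies measures and squared $L^2$ norms by the same factor. If $\ell\ge K^{N_2+2}h$, Lemma \ref{step} applies. It replaces $J$ by subcubes of side $\ell/K$ on which $|e|\lesssim\ell/K$.

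Start with $\ell=1$ and continue until $\ell<K^{N_2+2}h$. There are $O(1/a)$ stages, so all constants stay bounded. At each stage the cubes are disjoint, and the spectra of the $G_\zeta$ have overlap $O(h^{-d\kappa})$. By Plancherel's theorem the exceptional sets have the stated total measure. A final cube contains $O(K^{(N_2+2)d})$ values of $b$, and on it $|e|\le h^{1/2}$ if $a$ is small.
\end{proof}

\section{Proof of Theorem 1}
Assume (1), and write $T=T_\chi$. We shall find $\epsilon>0$ such that
\begin{equation}\label{main}
\|Tf\|_p+\lambda^{-1}\|\nabla Tf\|_p\lesssim\lambda^{-1/p-\epsilon}\|f\|_p
\end{equation}
when $f$ has spectrum in $\{|\xi|\sim\lambda\}$ and $\lambda$ is large. Bounded frequencies are trivial, so (2) follows by interpolation and dyadic summation. The gradient term is a sum of terms of the first type with other cutoffs, applied to $f$ and $\nabla f$. It is therefore enough to estimate $\|Tf\|_p$.

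We may assume that $\chi$ is supported in the interior of a set $Z\times I_0$ as in Section 2. Let $\eta$ be the variable dual to $y$. The region $|\eta|\ll\lambda$ is negligible, by integration by parts in $s$. After a finite decomposition, and rotations in $y$, we are reduced to
$$T_\lambda f=T(\varphi(D_y/\lambda)f).$$
Here $\varphi\in C_0^\infty$ is supported where $1/2\le|\eta|\le2$ and $|\bar\eta|\le\eta_1/10$. By the rapid decay of the kernel, we may also assume that $f$ is supported in a fixed ball.

Let $h\sim\lambda^{-1/2}$. Let $\psi$ denote tensor powers of a function in $C_0^\infty(-1,1)$ whose integer translates sum to $1$. For $\zeta=(z_\zeta,s_\zeta,b_\zeta)\in\mathcal M_h$ put
$$m_\zeta(\eta)=\varphi(\eta/\lambda)\,\psi\Big(\frac{b-b_\zeta}h\Big),\quad\text{where } Q(z_\zeta,s_\zeta)^{-1}\eta=\lambda\mu(1,b),$$
$$F_\zeta(z)=\psi\Big(\frac{z-z_\zeta}h\Big)\int\psi\Big(\frac{s-s_\zeta}h\Big)\chi(z,s)\,(m_\zeta(D_y)f)(s,\gamma(z,s))\,ds .$$
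Then $T_\lambda f=\sum_\zeta F_\zeta$.

Fix a small $\kappa>0$. An error is called negligible if it is $O(h^n\|f\|_2)$ in $L^2\cap L^\infty$ for every $n$. We omit such errors. In factors $h^{-C\kappa}$, the number $C$ depends only on $d$.

For $|z-z_\zeta|\lesssim h$, the phase $\eta\cdot\gamma(z,s)$ is affine in $z$ up to a function which is uniformly smooth at scale $h$. Hence $F_\zeta$ differs negligibly from a function with spectrum within $\lambda h^{1-\kappa}$ of
$$\{\lambda\mu E(z_\zeta,s_\zeta)(1,b_\zeta):1/4\le\mu\le4\}.$$
For fixed $z_\zeta$ these spectra have overlap $O(h^{-d\kappa})$. The supports belonging to different $z_\zeta$ have bounded overlap.

\begin{lemma}\label{packets}
For fixed $(z_\zeta,s_\zeta)$ and any box $J$,
\begin{equation}\label{p1}
\|F_\zeta\|_\infty\lesssim h\|f\|_\infty,\qquad\Big\|\sum_{b_\zeta\in J}F_\zeta\Big\|_\infty\lesssim h(\log1/h)^{d-1}\|f\|_\infty .
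\end{equation}
Moreover, there is a positive measure on $\R^{2d+1}$ of total mass at most $\|f\|_2^2$ with the following property. If $\mu_\zeta$ is the mass of the ball of radius $h^{1-\kappa}$ about $\pi(\zeta)$, then up to negligible errors
\begin{equation}\label{p2}
\|F_\zeta\|_2^2\lesssim h^{d+1}\mu_\zeta,\qquad\|F_\zeta\|_\infty^2\lesssim h^{-d}\mu_\zeta .
\end{equation}
\end{lemma}
\begin{proof}
The function $\sum_{b_\zeta\in J}\psi((b-b_\zeta)/h)$ is a sum of $O((\log1/h)^{d-1})$ smooth bumps adapted to boxes. After a linear change of $\eta$, each of the resulting multipliers lies in a bounded subset of $C_0^\infty$. So its kernel has bounded $L^1$ norm, which gives \eqref{p1}.

The map $f\mapsto F_\zeta$ has squared norm $O(h^{d+1})$ on $L^2$. This follows from the Schwarz inequality in $s$, since the fibers of $z\mapsto\gamma(z,s)$ in a cube of side $2h$ have measure $O(h^d)$. Its squared norm from $L^2$ to $L^\infty$ is $O(h^{-d})$, since the support of $m_\zeta$ has measure $O(h^{-d-1})$.

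Choose a real $g\in C_0^\infty((-1,1)^{d+1})$ with $\sum_kg(\cdot-k)^2=1$. The functions
$$g_{k,l}(X)=(2\pi h)^{-(d+1)/2}g(X/h-k)e^{il\cdot X/h},\qquad k,l\in\mathbb Z^{d+1},$$
form a Parseval frame. Put the mass $|\langle f,g_{k,l}\rangle|^2$ at the point $(x,y_1,P)$ which represents the point $hk$ and the hyperplane $l^\perp$. Those $l$ whose $y_1$ component vanishes are omitted.

The contribution of $g_{k,l}$ to $F_\zeta$ is negligible, with rapid decay in $k$ and $l$, unless three conditions hold. The point $hk$ must be within $h^{1-\kappa/2}$ of $(s_\zeta,\gamma(z_\zeta,s_\zeta))$, because the kernel of $m_\zeta$ decays at scale $h$. The $y$ part of $l/h$ must be within $h^{-1-\kappa/2}$ of some $\eta$ in the support of $m_\zeta$. The $s$ part of $l/h$ must be within $O(h^{-1-\kappa/2})$ of $-\eta\cdot\gamma'(z_\zeta,s_\zeta)$, by integration by parts in $s$. The terms satisfying these conditions are counted in $\mu_\zeta$, so their sum has squared norm at most $\mu_\zeta$. This proves \eqref{p2}.
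\end{proof}

A column has $O(h^{1-d})$ points. So \eqref{p2} gives, for every $\kappa>0$,
\begin{equation}\label{l2}
\sum_\zeta\|F_\zeta\|_2^2+\|T_\lambda f\|_2^2\lesssim h^{2-C\kappa}\|f\|_2^2 .
\end{equation}

Now let $|f|\le1$, so that $\|f\|_2\lesssim1$. Define
$$S=\{\zeta\in\mathcal M_h:\ \|F_\zeta\|_\infty>h^{21/20},\ |e(\zeta)|\le h^{1/2}\}.$$
By \eqref{p2}, $\mu_\zeta\gtrsim h^{d+21/10}$ on $S$. Taking a maximal disjoint family of the corresponding balls, we see that $S$ meets $O(h^{-d-21/10-C\kappa})$ columns. Thus Lemma \ref{split} applies if $\kappa$ is small, and $S=S_1\cup S_2$.

For each row, form the sum of the $F_\zeta$ with $\zeta\in S_2$. By \eqref{p2} and Lemma \ref{split}, the squared $L^2$ norms of these sums add up to at most
$$Ch^{d+1-C\kappa}\sum_{\zeta\in S_2}\mu_\zeta\lesssim h^{2+c_0-C\kappa}\|f\|_2^2 .$$
So all of them are at most $h^{c_0/4}$ in modulus outside a set of measure $O(h^{2+c_0/2-C\kappa}\|f\|_2^2)$. Consider a row on which $|e|\le h^{1/2}$. Its points outside $S$ contribute $O(h^{1/20})$, and its points in $S_1$ contribute $O(h^{c_0})$ by \eqref{p1}. Outside the same set, the full sum over such a row is therefore $O(h^{c_0/4})$.

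Fix a small $a$ with $(N+1)a\le c_0/4$, and take $\kappa$ much smaller than $a$. For each $z_\zeta$ apply Lemma \ref{iter} to the functions $h^\kappa F_\zeta(\cdot/\lambda)$. Its hypothesis holds by \eqref{p1}. Summing the exceptional sets with the help of \eqref{l2}, we get for small $h$
$$|\{|T_\lambda f|>h^{a/2}\}|\lesssim h^{2+a/2}\|f\|_2^2 .$$
Since $\|T_\lambda f\|_\infty\lesssim1$, this and \eqref{l2} give
$$\|T_\lambda f\|_4^4\lesssim h^{2+a/2}\|f\|_2^2 .$$
So $T_\lambda$ is of restricted type $(4,4)$ with norm $O(\lambda^{-1/4-a/16})$. Interpolate with the $L^\infty$ bound, and with \eqref{l2}, in which $\kappa$ is arbitrary. This gives \eqref{main} for $p\ne4$, and a further interpolation gives $p=4$.

Conversely, let $H=\{\phi=0\}$, $d\phi\ne0$, be totally geodesic. Take $\chi\ge0$ positive at a point of $Z_0\times I$ and with small support. Choose $\dot z$ such that the derivative of $\phi(s,\gamma(z,s))$ along $\dot z$ is nonzero near that support. Let $f$ be the characteristic function of $\{|\phi|<\delta\}$ in a fixed small ball, so that $\|f\|_p^p\lesssim\delta$. On the $c\delta$-neighborhood of a fixed piece of $Z_0$, which has measure comparable to $\delta^2$, we have $Tf(z)\gtrsim1$ and $Tf(z+C\delta\dot z)=0$. Boundedness into $L^p_\sigma$, $0<\sigma<1$, then forces $\delta^{2/p}\lesssim\delta^{\sigma+1/p}$. Hence $\sigma\le1/p$, and Theorem \ref{t1} is proved.

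\section{Proof of Theorem 2}
The map $(x,y,u)\mapsto(\ell_1,\ell_2,u)$ is an automorphism of $\HH$ which commutes with dilations. The function $V=u-xy/2$ satisfies
\begin{equation}\label{pol}
V(gg')=V(g)+V(g')-y(g)x(g').
\end{equation}
It follows that left translations and dilations carry saddles to saddles.

Consider the curves $g\,A_t\Gamma$, with parameter $z=(g,t)$. On a short arc we may rotate so that $\omega_1'\ne0$, and use $x$ as the variable $s$. Let $\sigma=dy/dx$ and $w=\vartheta/dx$ along the curve. Then $\sigma=\omega_2'/\omega_1'$ is a local coordinate on the arc, and $w=t\,\vartheta(\Gamma')/\omega_1'$. So \eqref{curv} implies \eqref{nd} with $d=2$. Since $dx=t\omega_1'\,dr$, we also have
\begin{equation}\label{ode}
d\sigma/dx=a_1(\sigma)/w,\qquad dw/dx=a_2(\sigma),
\end{equation}
where $a_1,a_2$ are analytic and $a_1$ does not vanish.

\begin{lemma}\label{nosurf}
If this family has a totally geodesic surface $H$, then $\Gamma$ lies in a saddle.
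\end{lemma}
\begin{proof}
We work in the open set of tangent directions given by the definition. Suppose that a tangent plane is vertical. On it $\sigma$ is fixed and $w$ fills an interval. Differentiating a defining function of $H$ twice along the curves shows that $a_1(\sigma)/w$ is a polynomial in $w$, which is absurd.

So $H$ is a graph over $(x,y)$, and $\vartheta=w_0\,dx+w_1\,dy$ on $H$. Differentiate $w=w_0+w_1\sigma$ and use \eqref{ode}. For $(x,y,\sigma)$ in an open set,
\begin{equation}\label{sff}
a_2(\sigma)-\frac{w_1a_1(\sigma)}{w_0+w_1\sigma}=\partial_xw_0+(\partial_yw_0+\partial_xw_1)\sigma+(\partial_yw_1)\sigma^2 .
\end{equation}
Subtract these identities at two points where the ratios $w_0:w_1$ differ. We find that $a_1$ is a polynomial divisible by $w_0+w_1\sigma$. If the ratio were not constant, $a_1$ would thus have infinitely many zeros.

Hence $\vartheta=\phi\,d\ell_1$ on $H$ for some linear form $\ell_1$ and some function $\phi$. The left side of \eqref{sff} is now independent of $(x,y)$, so $\phi$ is affine, say $\phi=\ell_2+b$. From $d\vartheta=-dx\wedge dy$ we get $d\ell_1\wedge d\ell_2=dx\wedge dy$, and integration gives \eqref{saddle}. So a subarc of $\Gamma$ lies in a saddle. By analyticity all of $\Gamma$ does.
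\end{proof}

Let $\Gamma$ be as in Theorem \ref{t2}, and let $2<p<\infty$. It suffices to bound the maximal function of
$$\mathcal A_tf(g)=\int f(g\,A_t\Gamma(r))\chi(r)\,dr,$$
where $\chi\ge0$ is smooth with small support. Put $M_jf=\sup_{2^j\le t\le2^{j+1}}|\mathcal A_tf|$. By Lemma \ref{nosurf}, estimate \eqref{main} is available. Combine it with the inequality
$$\sup_{[1,2]}|F|^p\lesssim\|F\|_p^p+\|F\|_p^{p-1}\|F'\|_p$$
in the variable $t$, and sum over dyadic frequencies. For $f$ supported in a fixed ball and some $\epsilon\in(0,1)$ we obtain
\begin{equation}\label{neg}
\|M_0f\|_p\lesssim\|f\|_{L^p_{-\epsilon}(\R^3)} .
\end{equation}

We sum the scales as in \cite[Section 4]{S}. Let $f*K(g)=\int f(g')K(g'^{-1}g)\,dg'$. Take an even nonnegative $\phi\in C_0^\infty$ of integral $1$ as in \cite[Section 3]{S}, and put $\phi_j=2^{-4j}\phi\circ A_{2^{-j}}$ and $\Delta_j=\phi_{j-1}-\phi_j$. By \cite[Lemma 6]{S} and its proof,
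$$\sum_j\|f*\Delta_j\|_2^2\lesssim\|f\|_2^2,\qquad\|\Delta_{j+l}*\Delta_j\|_1\lesssim2^{-c|l|}.$$
Interpolation between $L^2$ and $L^\infty$ gives, with a new $c>0$,
\begin{equation}\label{lp}
\sum_j\|f*\Delta_j\|_p^p\lesssim\|f\|_p^p,\qquad\sum_j\|f*\Delta_{j+l}*\Delta_j\|_p^p\lesssim2^{-cp|l|}\|f\|_p^p .
\end{equation}

Let $k\ge0$ and let $f$ be supported in a fixed ball. The cancellation of $\Delta_{-k}$ and duality give $\|f*\Delta_{-k}\|_{L^p_{-1}}\lesssim2^{-k}\|f\|_p$. So the norm in $L^p_{-\epsilon}$ is $O(2^{-\epsilon k}\|f\|_p)$. Apply \eqref{neg}, cover $\HH$ by left translates of the ball with bounded overlap, and dilate. For all $f$ and $j$ this yields
$$\|M_jf\|_p\lesssim\|f\|_p,\qquad\|M_j(f*\Delta_{j-k})\|_p\lesssim2^{-\epsilon k}\|f\|_p .$$
For continuous $f$ with compact support, write
$$f=f*\phi_j+\sum_{k\ge0}\sum_{l\in\mathbb Z}f*\Delta_{j-k+l}*\Delta_{j-k}.$$
The function $\sup_jM_j(f*\phi_j)$ is dominated by the Hardy--Littlewood maximal function of $\HH$. In the other terms we replace the supremum over $j$ by an $\ell^p$ sum and use \eqref{lp}. The result is
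$$\Big\|\sup_jM_jf\Big\|_p\lesssim\Big(1+\sum_{k\ge0}\sum_l\min(2^{-\epsilon k},2^{-c|l|})\Big)\|f\|_p\lesssim\|f\|_p .$$

For $p\le2$ we use Stein's example. With $\varrho=|(x,y)|$, let $f=(\varrho\log(1/\varrho))^{-1}$ for $\varrho<1/2$, $|u|<C$, and $f=0$ elsewhere. Then $f\in L^p$. Its integral over $g\,A_t\Gamma$ diverges if $g=(-t\omega(r),u)$ with $1<t<2$, $0<r<1$ and $|u|<1$. By \eqref{curv} these points form a set of positive measure. Approximating $f$ from below by continuous functions completes the proof.

\section{Proofs of Theorems 3 and 4}
We use an explicit Besicovitch construction (compare \cite{K}). For $\varepsilon\in\{0,1\}^N$ let
$$l_\varepsilon(X)=\sum_{i=1}^N\varepsilon_i2^{-i}(X-i/N),$$
$$B_N=\{(X,V):0<X<1,\ |V-l_\varepsilon(X)|<2^{-N}\text{ for some }\varepsilon\}.$$
If $(j-1)/N\le X\le j/N$, the terms with $i>j$ sum to $O(2^{-j}/N)$. So the section of $B_N$ at $X$ has length $O(1/N+2^{j-N})$, and $|B_N|\lesssim1/N$. The set $B_N$ contains a segment over $(0,1)$ of each slope in $[0,1)$. For $X\ge2$ the numbers $l_\varepsilon(X)$ are $2^{-N}$-separated, because $X-i/N$ is at least $1$ and decreases in $i$.

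\begin{proof}[Proof of Theorem \ref{t3}]
We may assume that $\ell_1=x$, $\ell_2=y$ and that all of $\Gamma$ lies in the saddle. For an open set $B\subset\R^2$, let $f$ be the characteristic function of $\{(x,V)\in B,\ |y|<C\}$. Then $\|f\|_p^p\lesssim|B|$, and $f$ is an increasing limit of continuous functions. Let $g=(x,y,u)$ and $v=V(g)$. By \eqref{pol}, the curve $g\,A_t\Gamma$ projects into the straight line
\begin{equation}\label{line}
V=v+ct^2+(bt-y)(X-x),\qquad X=x+t\omega_1(r).
\end{equation}

Suppose first that $b=0$ and $c\ne0$. Let $\phi$ be an affine map of $(-C,C)$ onto $(0,1)$, and let $B=\{(\phi(X),V)\in B_N\}$. For each $y$ in a fixed interval, $B$ contains a segment of slope $-y$ over $(-C,C)$. Given also $|x|<1$, the line \eqref{line} contains this segment for some $t\in[1,2]$ whenever $v$ is in a certain interval of length $3|c|$. So $M_\Gamma f\gtrsim1$ on a set of measure $\gtrsim1$, while $\|f\|_p^p\lesssim1/N$.

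Suppose next that $b\ne0$. Choose $r_0\in(0,1)$ with $\omega_1(r_0)\ne-2c/b$. Let $\phi$ be affine with $\phi(\omega_1(r_0))=1/2$ and $\phi(-2c/b)=3$. For $\delta\ll2^{-N}$ put $B=\{(\phi(X),V/\delta)\in B_N\}$. Let $(x,y)$ lie in a small fixed neighborhood of $(0,b)$. Consider a line
$$L(X)=\delta\big(l_\varepsilon(\phi(X))+\theta\big),\qquad0\le\theta\le2^{-N-1},$$
with slope $\sigma=O(\delta)$. It coincides with \eqref{line} if $t=(y+\sigma)/b$ and
$$v=L(x)-ct^2=L(x-2cy/b^2)-cy^2/b^2-c\sigma^2/b^2 .$$
Here $t$ is close to $1$, so a fixed arc about $r_0$ projects into $B$. Thus $M_\Gamma f(g)\gtrsim1$. Since $\phi(x-2cy/b^2)\ge2$, these values of $v$ fill $2^N$ disjoint intervals of length $\delta2^{-N-1}$. Hence $\|M_\Gamma f\|_p^p\gtrsim\delta$, while $\|f\|_p^p\lesssim\delta/N$.

In both cases we let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
For $\Gamma=(\omega,0)$ we have $\vartheta(\Gamma')=-\det(\omega,\omega')/2$, so the hypotheses in (1) are exactly \eqref{curv}. The curve lies in the saddle \eqref{saddle} if and only if $\ell_1(\ell_2+2b)=-2c$ on $\omega$. Since $\omega$ is curved, this requires $c\ne0$. Such equations describe precisely the hyperbolas with an asymptote through the origin. So (1) follows from Theorems \ref{t2} and \ref{t3}.

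For (2), take the hyperbola $y=1/x-3$ near the point $(1,-2)$. The parabola with the same $2$-jet there and with axis parallel to $(-1,2)$ has the origin in its interior. The same is then true of a sufficiently long ellipse with that $2$-jet. Glue a short arc of the hyperbola into this ellipse by means of a cutoff function. The change can be made arbitrarily small in $C^2$. The new curve is therefore smooth and convex, has nonvanishing curvature, and surrounds the origin. Theorem \ref{t3} applies to it.
\end{proof}

\end{document}
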